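\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{On Singularity Formation for the Euler-$\alpha$ and\\ Second Grade Fluid Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The three-dimensional Euler-$\alpha$ and second grade fluid equations are locally well-posed in $H^s$ for $s>5/2$. We show that they are not globally well-posed in this class: for $s$ close to $5/2$, and for any viscosity, there are solutions of arbitrarily small energy whose velocity gradient becomes infinite in finite time. The same happens in the plane for $s$ slightly larger than $2$, although planar solutions with $H^3$ data are global. More generally, we construct singularities in $H^s(\R^d)$, $s>1+d/2$, for the incompressible geodesic equation of the $H^k$ metric whenever $d/4<k<1+d/2$. The upper limit cannot be raised, and in two dimensions the lower limit cannot be lowered. The proof rests on the observation of Elgindi and Jeong that nonlocal stretching dominates when a profile varies like a small power of the distance to a point. The three-dimensional problem for $C^\infty$ data remains open.
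\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Synopsis}

The Euler-$\alpha$ equations describe an incompressible fluid whose circulation is carried by a smoothed velocity. With a viscous term, they are the equations of a fluid of second grade. The smoothing gains two derivatives and makes the $H^1$ norm of the velocity an energy. Whether it also prevents singularities in three dimensions is a long-standing question; see \cite{HL,LT}.

We answer this question in the negative at the lower end of the Sobolev class in which the equations are locally well-posed. Our starting point is an idea that Elgindi and Jeong \cite{EJ} introduced for one-dimensional vorticity models. If a profile is a function of $|x|^\beta$ with $\beta$ small, then the stretching at the origin collects contributions from about $1/\beta$ dyadic scales, while the competing transport effects do not gain this factor. We use a potential vorticity of this kind, with infinite total circulation. Initially it is squeezed against an axis, where it induces very little strain, and the velocity is in $H^s$ with $s>1+d/2$. The flow then pulls it off the axis, one scale after another, in finite time.

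\subsection{The equations}

Let $d\in\{2,3\}$, $\alpha>0$, $k>0$ and $\nu\ge0$. We study
\begin{equation}\label{eq:main}
\partial_t v+u\cdot\nabla v+(\nabla u)^Tv+\nabla p=\nu\Delta u,\qquad \dv u=0,\qquad v=(1-\alpha^2\Delta)^k u
\end{equation}
on $\R^d$, where $((\nabla u)^Tv)_i=\sum_j v_j\partial_iu_j$. \emph{We always take $\nu=0$ when $k\neq1$.}

For $k=1$ and $\nu=0$ these are the Euler-$\alpha$, or Lagrangian averaged Euler, equations of Holm, Marsden and Ratiu \cite{HMR}. For $k=1$ and $\nu>0$ they are the second grade fluid equations \cite{DF}. For $\nu=0$ and any $k$, they describe geodesics of the right-invariant $H^k$ metric on the group of volume-preserving diffeomorphisms. The value $k=0$ would give the Euler equations. The field $\curl v$ is called the potential vorticity.

\subsection{Earlier work}

\subsubsection{Local and global existence}

For $k=1$, local well-posedness in $H^s$ with $s>1+d/2$ goes back to Marsden, Ratiu and Shkoller \cite{MRS} and Shkoller \cite{S}. For second grade fluids, Cioranescu and Ouazar \cite{CO} constructed $H^3$ solutions, globally in two dimensions and locally in three. Small three-dimensional solutions are global when $\nu>0$ \cite{CG}. Continuation criteria for large ones were given by Hou and Li \cite{HL}.

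Global results are available when the potential vorticity reduces to a transported scalar. In the plane it may even be a finite measure, by Oliver and Shkoller \cite{OS}. For axisymmetric flows without swirl, see Busuioc and Ratiu \cite{BR} and Jiu, Niu, Titi and Xin \cite{JNTX}. These arguments use a Lebesgue or measure norm of the transported scalar. Such a norm need not be finite for $u\in H^s$ with $s$ near $1+d/2$, so even in the plane they do not cover the whole local class.

Far below that class, Beekie and Novack \cite{BN} constructed weak solutions that do not conserve energy. To our knowledge, no finite-time singularity was known for either equation in a class where it is locally well-posed.

\subsubsection{Slowly varying singularities}

After \cite{EJ}, Elgindi \cite{E} used a small H\"older exponent to prove blow-up for the three-dimensional Euler equations with $C^{1,\beta}$ velocity. For axisymmetric flows without swirl, all $\beta<1/3$ have now been reached \cite{S26,SWZZ}. Further constructions for the unforced Euler equations appeared in 2026 \cite{OAI,ABC,Z}. These results concern $k=0$, and we do not use them.

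The work closest to ours in method is that of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} on the Euler equations. From it we take the plan of arranging vorticity on infinitely many scales, solving backward from the singular time, and passing to the limit from finitely many scales. The use of odd symmetry to obtain a strain with a sign comes from Kiselev and \v{S}ver\'ak \cite{KS} and Bourgain and Li \cite{BL}. The latter also produce large deformation by adding up many dyadic scales.

\subsubsection{Other Lagrangian models}

Tao \cite{T} proved blow-up for systems in which the Biot--Savart law is replaced by specially designed operators. If the constraint $\dv u=0$ is dropped from \eqref{eq:main}, solutions can break down by compression; see \cite{BPV} and its references. Neither mechanism applies to \eqref{eq:main}.

\subsection{The setting and the main results}

Throughout,
\[
s_c=1+\frac d2,\qquad \frac d4<k<s_c .
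\]
Solutions are understood in the weak sense \eqref{eq:weak}. For $k=1$ and $u\in H^s$ with $s>s_c$, this is just \eqref{eq:main} in the sense of distributions.

\begin{theorem}\label{thm:1}
Let $d\in\{2,3\}$ and $k=1$. There are constants $\beta,C>0$, depending only on $d$, with the following property. Given $\alpha,\delta,T>0$ and $\nu\ge0$ with $\nu T\le\alpha^2$, there is a divergence-free field $u_0$ with
\[
u_0\in H^s(\R^d)\quad\text{for all } s<s_c+\beta,\qquad \|u_0\|_{H^1}\le\delta,
\]
whose solution blows up at time $T$.

More precisely, for $s_c<s<s_c+\beta$ the equation \eqref{eq:main} has a unique solution $u\in C([0,T);H^s)$ with this initial value, and
\begin{equation}\label{eq:rate}
\frac1{T-t}\le-\partial_du_d(t,0)\le\|\nabla u(t)\|_{L^\infty}\le\frac{C}{T-t},\qquad 0\le t<T.
\end{equation}
\end{theorem}

The value $k=1$ plays no special role in the mechanism.

\begin{theorem}\label{thm:2}
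Let $d\in\{2,3\}$, $d/4<k<1+d/2$ and $\nu=0$. There are $\beta,C>0$, depending only on $d$ and $k$, such that for all $\alpha,\delta,T>0$ the equation \eqref{eq:main} has a solution $u$ which belongs to $C([0,T);H^s)$ for every $s<s_c+\beta$, has $\|u(0)\|_{H^k}\le\delta$, and satisfies \eqref{eq:rate}.
\end{theorem}

We prove uniqueness only for $k=1$. For every $k$, however, our solutions are limits of smooth ones, and this rules out an a priori estimate for smooth solutions.

\begin{corollary}\label{cor}
In the setting of either theorem, let $s_c<s<s_c+\beta$. There are solutions $u^N\in C^1([0,T];H^\infty)$ of \eqref{eq:main} such that
\[
\sup_N\|u^N(0)\|_{H^s}<\infty,\qquad \lim_{N\to\infty}\|\nabla u^N(T)\|_{L^\infty}=\infty .
\]
\end{corollary}

\begin{remark}
If $k>s_c$, the conserved $H^k$ norm controls $\|\nabla u\|_{L^\infty}$, so the upper limit on $k$ cannot be raised. If $d=2$ and $0<k\le1/2$, then $u_0\in H^s$ with $s>2$ gives $\curl v_0\in L^p$ for some $p>1/k$. This norm is conserved and again controls $\|\nabla u\|_{L^\infty}$. So in the plane the lower limit is sharp as well. We make no claim about $k=s_c$, or about $k\le3/4$ in three dimensions.
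\end{remark}

\begin{remark}
The number $\beta$ is small. In particular, Theorem \ref{thm:1} does not decide whether three-dimensional solutions with $H^3$ or $C^\infty$ data can blow up. In two dimensions some restriction on $s$ is necessary, because $H^3$ solutions are global. There we obtain two different behaviors in two subcritical spaces, as was conjectured in \cite{EJ} for the De Gregorio model.
\end{remark}

\subsection{A toy model}

This subsection is motivation and is not used in the proofs. Let $\tau=T-t$, and suppose that at $\tau=0$ the potential vorticity has size $\beta|x|^{-2k-\beta}$. Each dyadic shell then produces a strain of size $\beta R$, where $R=|x|^{-\beta}$. The shells outside it together produce a strain of size $R$, and they act on it almost linearly.

Keep only this linear action. If the shell labelled by $R$ has been stretched along the axis by the factor $e^{\ell(\tau,R)}$, we arrive at
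\begin{equation}\label{eq:toy}
\partial_\tau\ell(\tau,R)=\int_0^R\Phi\big(\ell(\tau,R')\big)\,dR',\qquad \ell(0,R)=0 .
\end{equation}
Here $\Phi>0$ records how the strain produced by a shell depends on its shape. For $\Phi(\ell)=e^{-c\ell}$, this is a time-reversed form of the fundamental model of \cite{E}, and
\[
e^{\ell}=\Big(1+\frac{c\,\tau R}{2}\Big)^{2/c}.
\]
In general $\ell$ is a function of $y=\tau R$, and $e^\ell$ grows like $y^\sigma$ with $\sigma=\lim_{y\to\infty}y\ell'(y)$. A stretched shell is thin, and its velocity is smaller by a power of $e^{-\ell}$. If $\sigma$ is large, this outweighs the growth of $R$, and the velocity is regular for each $\tau>0$.

The exponent $2/c$ is too small for our estimates, so we change $\Phi$. If the shells start very flat, with height $e^{-L}$ times their width, then $\Phi$ \emph{increases} for $0\le\ell\le L/2$. On that range \eqref{eq:toy} gives $y\ell'\ge\ell$, and $y\ell'$ is always nondecreasing. Hence $\sigma\ge L/2$, which is as large as we wish.

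\subsection{The main steps in the proofs}

\begin{enumerate}
\item \emph{The velocity of a thin shell.} The strain at the origin is given by a kernel with a sign. When a shell is stretched along the axis, its velocity decays in $C^1$ and in $H^{s_c}$. This uses only the size and the support of the potential vorticity, so we never estimate its derivatives.
\item \emph{A lower bound for the stretching.} We solve backward from a sum of finitely many flat shells. The monotonicity seen in the toy model survives, and it makes every shell thin at a prescribed polynomial rate.
\item \emph{Control of the nonlinear part of the flow.} Because of this rate, the total nonlinear distortion of any shell is $O(\beta)$. This closes a continuity argument, uniformly in the number of shells. We then let that number tend to infinity.
\end{enumerate}

\subsection{Organization of the paper}

Section \ref{sec:velocity} carries out the first step, and Section \ref{sec:backward} the other two. The main results are deduced in Section \ref{sec:proofs}. Section \ref{sec:smooth} comments on smoother data. The Appendix contains the facts about existence and uniqueness that we need.

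\subsubsection*{Notation}
Replacing $u(t,x)$ by $\frac T\alpha u(Tt,\alpha x)$ reduces everything to
\[
\alpha=1,\qquad T=1,\qquad 0\le\nu\le1,
\]
which we assume from now on. We put
\[
A=(1-\Delta)^k,\qquad \kappa=d+2-2k=2(s_c-k)\in(0,d+1),
\]
and $\|u\|_{H^s}=\|(1-\Delta)^{s/2}u\|_{L^2}$. The Leray projection is $\mathbb P$. Points are written $x=(x',z)$ with $z=x_d$, and $r=|x'|$. Constants $c,C$ depend only on $d$ and $k$ unless we say otherwise, and $X\simeq Y$ means $cY\le X\le CY$.

\section{The velocity of a thin shell}\label{sec:velocity}

\subsection{Symmetric flows}

We call a vector field \emph{symmetric} if it commutes with the group $O(d-1)\times O(1)$. Such a field has the form $u=u^r\,x'/r+u^ze_d$, where $u^r(r,z)$ is even in $z$ and $u^z(r,z)$ is odd in $z$. For smooth symmetric $u$,
\begin{equation}\label{eq:averages}
\frac{u^r}{r}=\int_0^1\partial_ru^r(\theta r,z)\,d\theta,\qquad \frac{u^z}{z}=\int_0^1\partial_zu^z(r,\theta z)\,d\theta .
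\end{equation}
If also $\dv u=0$, then
\begin{equation}\label{eq:origin}
\nabla u(0)=\partial_zu^z(0)\,\mathrm{diag}\Big(-\frac1{d-1},\dots,-\frac1{d-1},1\Big).
\end{equation}
We write $\rot u=\partial_zu^r-\partial_ru^z$. Then $|\rot u|=|\curl u|$, so that $\|\rot u\|_{L^2}=\|\nabla u\|_{L^2}$ for divergence-free $u$.

Smooth solutions of \eqref{eq:main} keep this symmetry, by uniqueness. Let $q=\rot v$ and $\omega=\rot u$. Taking the curl, and using $\Delta u=u-v$ when $k=1$, we get
\begin{equation}\label{eq:pv}
(\partial_t+u\cdot\nabla)\frac{q}{r^{d-2}}=-\nu\,\frac{q-\omega}{r^{d-2}}\qquad\text{in }\{r>0\}.
\end{equation}

\subsection{The strain at the origin}

A function $q(r,z)$ is \emph{admissible} if it is smooth, odd in $z$, and compactly supported in $\{r>0\}$. For such $q$ define
\[
f(r,z)=\int_r^\infty q(r',z)\,dr',\qquad F(r,z)=\int_{-\infty}^zf(r,z')\,dz',\qquad \mathcal U[q]=A^{-1}\mathbb P(fe_d).
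\]
Both $f$ and $F$ lie in $C_c^\infty(\R^d)$; for $F$ this uses that $f$ is odd in $z$. The field $U=\mathcal U[q]\in H^\infty$ is symmetric and divergence free, and $\rot AU=-\partial_rf=q$.

Let $G_\mu(x)=(4\pi\mu)^{-d/2}e^{-|x|^2/4\mu}$ be the heat kernel, and let
\[
\gamma(\mu)=c_k\int_0^\mu y^{k-1}e^{-y}\,dy\simeq\min(\mu^k,1),
\]
with $c_k$ chosen so that $\gamma(\infty)=1$. Since $\int_0^\infty\gamma(\mu)e^{-\mu|\xi|^2}d\mu=|\xi|^{-2}(1+|\xi|^2)^{-k}$, we have
\begin{equation}\label{eq:rep}
U=\int_0^\infty\gamma(\mu)\,(\nabla\partial_z-e_d\Delta)(G_\mu*f)\,d\mu .
\end{equation}

\begin{lemma}\label{lem:kernel}
For admissible $q$ and $U=\mathcal U[q]$,
\[
\partial_zU^z(0)=\int_{\R^d} rz\,K(|x|)\,q(x)\,dx .
\]
Here $0<K(\varrho)\le C\varrho^{-\kappa}$ for all $\varrho>0$, and $K(\varrho)\ge c\varrho^{-\kappa}$ for $\varrho\le20$.
\end{lemma}

\begin{proof}
By \eqref{eq:rep}, $U^z=-\int\gamma\,\Delta'G_\mu*f\,d\mu$, where $\Delta'$ is the Laplacian in $x'$. The function $\partial_z\Delta'G_\mu$ is odd, so
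\[
-(\partial_z\Delta'G_\mu*f)(0)=\int\partial_z\Delta'G_\mu\,f\,dx=\int\partial_r\partial_zG_\mu\,q\,dx=\int\frac{rz}{4\mu^2}\,G_\mu\,q\,dx .
\]
This gives the formula, with $K=\int_0^\infty\gamma(\mu)(4\mu^2)^{-1}G_\mu\,d\mu$. The upper bound follows from $\gamma\le C\mu^k$ and
\begin{equation}\label{eq:heatint}
\int_0^\infty\mu^{k-2-d/2}e^{-\varrho^2/4\mu}\,d\mu=C\varrho^{-\kappa},
\end{equation}
where the integral converges because $\kappa>0$. For the lower bound, keep only $\mu\le\varrho^2$, where $\gamma\ge c\mu^k$.
\end{proof}

\subsection{Estimates for a stretched shell}

Set
\[
\eta=\min\Big\{\frac{\kappa}{4(d+1)},\ k-\frac d4\Big\}.
\]
Then $0<\eta<1/4$ and $\eta<2k-1$.

\begin{lemma}\label{lem:shell}
Let $0<\lambda\le1$, $\ell\ge0$, $\Gamma>0$ and $M\ge1$. Suppose that $q$ is admissible and
\[
\supp q\subset\big\{r\le M\lambda e^{-\frac{\ell}{d-1}},\ |z|\le M\lambda e^\ell\big\},\qquad |q|\le M\,\Gamma\lambda^{-2k}e^{-\frac{d-2}{d-1}\ell}.
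\]
Then $U=\mathcal U[q]$ satisfies, with constants depending also on $M$,
\begin{align}
\|\nabla U\|_{L^\infty}&\le C\Gamma e^{-4\eta\ell},\label{eq:sup}\\
|\nabla U(x)-\nabla U(0)|&\le C\Gamma e^{-4\eta\ell}(|x|/\lambda)^\eta,\label{eq:near}\\
|\nabla U(x)|&\le C\Gamma e^{-3\eta\ell}(\lambda/r)^\eta,\label{eq:far}\\
\|U\|_{H^s}&\le C\Gamma\lambda^{s_c-s}&&\text{for }k\le s\le2k+1,\label{eq:Hs}\\
\|U\|_{H^s}&\le C\Gamma\lambda^{s_c-s}e^{-\eta\ell}&&\text{for }s_c\le s\le s_c+\eta.\label{eq:Hsgain}
\end{align}
\end{lemma}

\begin{proof}
The functions $f$ and $F$ are supported in the same cylinder as $q$, whose volume is $C\lambda^d$. Integrating the bound on $q$ in $r$, and then in $z$, gives
\begin{equation}\label{eq:fF}
\|f\|_{L^\infty}\le C\Gamma\lambda^{1-2k}e^{-\ell},\qquad \|F\|_{L^\infty}\le C\Gamma\lambda^{2-2k},\qquad \|F\|_{L^1}\le C\Gamma\lambda^\kappa .
\end{equation}

\medskip
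\textbf{(i) Proof of \eqref{eq:sup} and \eqref{eq:near}.}
Let $\theta\in\{0,\eta\}$. Write $[\,\cdot\,]_\theta$ for the sup norm if $\theta=0$, and for the $C^\theta$ seminorm otherwise. Since $f=\partial_zF$,
\[
[\nabla^3G_\mu*f]_\theta\le C\mu^{-\frac{3+\theta}2}\min\big(\|f\|_{L^\infty},\ \mu^{-\frac{d+1}2}\|F\|_{L^1}\big).
\]
Insert this in \eqref{eq:rep} and substitute $\mu=\lambda^2y$. Using \eqref{eq:fF},
\[
[\nabla U]_\theta\le C\Gamma\lambda^{-\theta}\int_0^\infty y^{\frac{2k-1-\theta}2}\min\big(e^{-\ell},y^{-\frac{d+1}2}\big)\frac{dy}y
= C\Gamma\lambda^{-\theta}e^{-\frac{\kappa+\theta}{d+1}\ell}.
\]
The integral converges because $0<2k-1-\theta<d+1$. As $4\eta\le\kappa/(d+1)$, both estimates follow.

\medskip
\textbf{(ii) Proof of \eqref{eq:far}.}
For $r\le2M\lambda$ this follows from \eqref{eq:sup}. For $r>2M\lambda$, the distance from $x$ to $\supp F$ is at least $r/2$. We have $|\nabla^4G_\mu(x)|\le C\mu^{-2-d/2}e^{-|x|^2/8\mu}$, so \eqref{eq:rep} and \eqref{eq:heatint} give
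\[
|\nabla U(x)|\le C\|F\|_{L^1}r^{-\kappa}\le C\Gamma(\lambda/r)^\kappa .
\]
Multiply the power $1/4$ of this bound by the power $3/4$ of \eqref{eq:sup}, and use $\eta\le\kappa/4$.

\medskip
\textbf{(iii) Proof of \eqref{eq:Hs} and \eqref{eq:Hsgain}.}
Let $\mathcal N_s=\Gamma^{-1}\lambda^{s-s_c}\|U\|_{H^s}$, which is a log-convex function of $s$. We have
\[
\|U\|_{H^{2k}}\le\|f\|_{L^2}\le C\Gamma\lambda^{s_c-2k}e^{-\ell},\qquad \|\nabla U\|_{H^{2k}}=\|q\|_{L^2}\le C\Gamma\lambda^{s_c-2k-1}.
\]
Thus $\mathcal N_{2k}\le Ce^{-\ell}$ and $\mathcal N_{2k+1}\le C$. Since $|\hat f(\xi)|\le|\xi|\,\|F\|_{L^1}$,
\[
\|U\|_{H^k}^2\le C\|F\|_{L^1}^2\int_{|\xi|\le1/\lambda}|\xi|^{2-2k}\,d\xi+C\lambda^{2k}\|f\|_{L^2}^2\le C\Gamma^2\lambda^\kappa,
\]
that is, $\mathcal N_k\le C$. Interpolation now gives, for $k\le s\le2k+1$,
\[
\mathcal N_s\le Ce^{-\theta(s)\ell},\qquad \theta(s)=\min\Big(\frac{s-k}k,\ 2k+1-s\Big).
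\]
This proves \eqref{eq:Hs}. If $s_c\le s\le s_c+\eta$, then $(s-k)/k\ge\kappa/(d+2)\ge\eta$ and $2k+1-s\ge2(k-d/4)-\eta\ge\eta$. This proves \eqref{eq:Hsgain}.
\end{proof}

\section{Solving backward from a singular profile}\label{sec:backward}

If $u$ solves \eqref{eq:main}, then $U(\tau)=-u(1-\tau)$ solves the same equation with $\nu$ replaced by $-\nu$, and conversely. The viscous term acts as a bounded operator on $v$, so this backward problem is also well-posed for smooth data (Lemma \ref{lem:smooth}). In this section $q=\rot AU$ and $\omega=\rot U$.

\subsection{The data and the decomposition into shells}

There are three parameters, chosen in this order:
\[
L\ge1,\qquad \beta\in(0,\eta],\qquad \eps\in(0,1].
\]
No constant in this section depends on $\beta$, on $\eps$, or on the number of shells. For $j\ge0$ let
\[
\lambda_j=\eps2^{-j},\qquad R_j=2^{\beta j},\qquad \Gamma_j=\beta R_j .
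\]
Since $2^\beta-1\le\beta$,
\begin{equation}\label{eq:sumGamma}
\sum_{i<j}\Gamma_i\ge R_j-1 .
\end{equation}

Fix a nonnegative $\chi\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}\chi(2^jr)=1$ for $r>0$. Fix also a nonnegative $g_0\in C_c^\infty((1,2))$ that is not identically zero. Put $g(y)=\mathrm{sgn}(y)g_0(e^L|y|)$ and
\begin{equation}\label{eq:data}
q_j^0=\beta\eps^\beta\,r^{-2k-\beta}\,g(z/r)\,\chi(r/\lambda_j).
\end{equation}
These functions are admissible, and $zq_j^0\ge0$. On the support of $q_j^0$,
\begin{equation}\label{eq:supp0}
\tfrac12\lambda_j\le r\le2\lambda_j,\qquad \tfrac12e^{-L}\lambda_j\le|z|\le4e^{-L}\lambda_j .
\end{equation}
Moreover, with constants independent of $L$,
\begin{equation}\label{eq:size0}
|q_j^0|\le C\Gamma_j\lambda_j^{-2k},\qquad \int\frac{|q_j^0|}{r^{d-2}}\,dx\simeq e^{-L}\Gamma_j\lambda_j^{2-2k}.
\end{equation}

Fix $N\ge1$, and let $U$ be the smooth solution of the backward problem with
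\[
U(0)=\sum_{j=0}^N\mathcal U[q_j^0].
\]
Let $X(\tau,x)$ be its flow, with coordinates $X^r$ and $X^z$. The flow preserves volume, the axis $\{r=0\}$, and each of the half-spaces $\{\pm z>0\}$. For $0\le j\le N$, define $q_j$ by
\begin{equation}\label{eq:qj}
q_j(\tau,X(\tau,x))=e^{\nu\tau}\Big(\frac{X^r(\tau,x)}{r}\Big)^{d-2}q_j^0(x).
\end{equation}
Each $q_j(\tau)$ is admissible, and $zq_j\ge0$. Set
\[
U_j=\mathcal U[q_j],\qquad \tilde U=U-\sum_{j=0}^NU_j,\qquad \tilde q=\rot A\tilde U=q-\sum_{j=0}^Nq_j .
\]
By \eqref{eq:pv}, with the sign of $\nu$ reversed,
\begin{equation}\label{eq:rem}
(\partial_\tau+U\cdot\nabla)\frac{\tilde q}{r^{d-2}}=\nu\,\frac{\tilde q-\omega}{r^{d-2}},\qquad \tilde q(0)=0 .
\end{equation}
In particular, $\tilde q=0$ and $\tilde U=0$ when $\nu=0$.

The strain produced by the $j$th shell, and the stretching it receives from the shells outside it, are
\[
a_j(\tau)=\partial_zU_j^z(\tau,0),\qquad \ell_j(\tau)=\sum_{i<j}\int_0^\tau a_i(\tau')\,d\tau' .
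\]
Lemma \ref{lem:kernel} shows that $a_j\ge0$. Hence $\ell_j(\tau)$ is nondecreasing in both $j$ and $\tau$, and $\ell_0=0$.

We argue by continuity. Until Proposition \ref{prop:main}, we work on an interval $[0,\tau_*]\subset[0,1]$ on which $U$ exists and the following bounds hold for all $j\le N$ and $x\in\supp q_j^0$:
\begin{equation}\label{eq:H}
\Big|\log\frac{X^r}{r}+\frac{\ell_j}{d-1}\Big|\le1,\qquad \Big|\log\frac{X^z}{z}-\ell_j\Big|\le1,\qquad \|\tilde q\|_{L^2}\le1 .
\end{equation}
By \eqref{eq:supp0}--\eqref{eq:qj}, Lemma \ref{lem:shell} then applies to $q_j(\tau)$ with $(\lambda,\ell,\Gamma)=(\lambda_j,\ell_j(\tau),\Gamma_j)$ and a fixed $M$.

\subsection{A lower bound for the stretching}

\begin{lemma}\label{lem:stretch}
There are $c_1>0$, independent of $L$, and $C_L\ge1$ such that, under \eqref{eq:H},
\[
\ell_j'(\tau)\ge\frac{c_1L}{\tau}\qquad\text{whenever }\tau R_j\ge C_L .
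\]
\end{lemma}

\begin{proof}
The constants $c,C$ in this proof are independent of $L$. By Lemma \ref{lem:kernel}, \eqref{eq:qj} and conservation of volume,
\[
a_i(\tau)=e^{\nu\tau}\int(X^r)^{d-1}X^z\,K(|X|)\,\frac{q_i^0(x)}{r^{d-2}}\,dx .
\]
On $\supp q_i^0$, \eqref{eq:supp0} and \eqref{eq:H} give $(X^r)^{d-1}|X^z|\simeq e^{-L}\lambda_i^d$.

Suppose that $\ell_i(\tau)\le L/2$. Then $e^{\ell_i-L}\le e^{-\ell_i/(d-1)}$, so the shell is still at least as wide as it is tall, up to a constant. Therefore $|X|\simeq\lambda_ie^{-\ell_i/(d-1)}$ and $|X|\le6e<20$. Using both bounds on $K$, and \eqref{eq:size0}, we find
\begin{equation}\label{eq:aflat}
a_i(\tau)\simeq e^{-2L}\,\Gamma_i\,e^{\frac{\kappa}{d-1}\ell_i(\tau)}\qquad\text{if }\ell_i(\tau)\le L/2 .
\end{equation}

If $\ell_j(\tau)<L/2$, then \eqref{eq:aflat} holds for all $i<j$ at all earlier times. With \eqref{eq:sumGamma}, this gives
\[
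L/2>\ell_j(\tau)\ge ce^{-2L}\tau(R_j-1).
\]
Since $\tau\le1$, it follows that $\tau R_j<C_L$ for a suitable $C_L\ge1$.

Now let $\tau R_j\ge C_L$, so that $\ell_j(\tau)\ge L/2$. Let $J\le j$ be the smallest index with $\ell_J(\tau)\ge L/2$. For $i<J$ and $\tau'\le\tau$ we have $\ell_i(\tau')\le\ell_i(\tau)<L/2$. Hence $a_i(\tau')\le Ca_i(\tau)$ by \eqref{eq:aflat}, and
\[
\frac L2\le\ell_J(\tau)=\sum_{i<J}\int_0^\tau a_i(\tau')\,d\tau'\le C\tau\sum_{i<J}a_i(\tau)\le C\tau\,\ell_j'(\tau).\qedhere
\]
\end{proof}

We now fix $L\ge1$ with $c_1L\ge2/\eta$. It depends only on $d$ and $k$, and from here on constants may depend on it. Integrating Lemma \ref{lem:stretch} from $C_L/R_j$ to $\tau$, and using $\ell_j\ge0$ at earlier times, we obtain
\begin{equation}\label{eq:decay}
\Gamma_je^{-\eta\ell_j(\tau)}\le CE_j(\tau),\qquad E_j(\tau):=\frac{\beta R_j}{(1+\tau R_j)^2}.
\end{equation}
These functions satisfy
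\begin{equation}\label{eq:E}
\int_0^\infty E_j\,d\tau=\beta,\qquad \sum_{j\ge0}E_j(\tau)\le C\int_1^\infty\frac{dR}{(1+\tau R)^2}\le\frac C\tau .
\end{equation}
The second estimate holds because $R_{j+1}-R_j\simeq\beta R_j$ and $R_{j+1}\le2R_j$. The contrast in \eqref{eq:E} is where the small exponent enters: one shell has a total effect of size $\beta$, while all of them together give a strain of size $1/\tau$.

By \eqref{eq:sup} and \eqref{eq:decay}, $a_i\le CE_i$. Consequently
\begin{equation}\label{eq:increments}
0\le\ell_j-\ell_i\le C\beta(j-i)\qquad\text{for }i\le j .
\end{equation}

\subsection{The viscous remainder}

\begin{lemma}\label{lem:rem}
Under \eqref{eq:H},
\[
\|U\|_{H^k}\le C\eps^{\kappa/2},\qquad \|\tilde q\|_{L^2}+\|\tilde U\|_{H^3}\le C\eps^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Hs} and $\beta\le\eta\le\kappa/4$,
\[
\sum_j\|U_j\|_{H^k}\le C\sum_j\Gamma_j\lambda_j^{\kappa/2}\le C\eps^{\kappa/2}.
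\]
The energy identity gives $\|U(\tau)\|_{H^k}\le e^{\nu\tau}\|U(0)\|_{H^k}$, and the first estimate follows.

For the second we may assume $\nu>0$, so that $k=1$ and $\kappa=d$. Then $\|\tilde U\|_{L^2}\le C\eps$ and $\|\nabla\tilde U\|_{H^2}=\|\tilde q\|_{L^2}$, whence
\begin{equation}\label{eq:tildeU}
\|\tilde U\|_{H^3}\le C(\eps+\|\tilde q\|_{L^2}).
\end{equation}
It remains to estimate $\tilde q$. By \eqref{eq:rem},
\begin{equation}\label{eq:duhamel}
\tilde q(\tau,X(\tau,x))=-\nu\int_0^\tau e^{\nu(\tau-\tau')}\Big(\frac{X^r(\tau,x)}{X^r(\tau',x)}\Big)^{d-2}\omega(\tau',X(\tau',x))\,d\tau' .
\end{equation}
If $d=2$, this gives $\|\tilde q\|_{L^2}\le C\sup_\tau\|\omega\|_{L^2}\le C\eps$.

Let $d=3$. By \eqref{eq:Hs} and $\beta<1/4$, we have $\sum_j\|U_j\|_{H^2}\le C\sum_j\Gamma_j\lambda_j^{1/2}\le C\eps^{1/2}$. Therefore
\[
\|U\|_{H^2}\le C(\eps^{1/2}+\|\tilde q\|_{L^2})\le C .
\]
In particular $U$ is bounded, so the ratio in \eqref{eq:duhamel} is at most $1+C/X^r(\tau',x)$. Also $|\omega|/r\le|\nabla\curl U|$, because $\curl U$ is $\omega$ times the unit azimuthal vector. Thus
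\[
\|\tilde q(\tau)\|_{L^2}\le C\int_0^\tau\|U\|_{H^2}\,d\tau'\le C\int_0^\tau\big(\eps^{1/2}+\|\tilde q\|_{L^2}\big)\,d\tau' .
\]
Gr\"onwall's inequality and \eqref{eq:tildeU} complete the proof.
\end{proof}

\subsection{Closing the estimates}

\begin{proposition}\label{prop:main}
There are $\beta\in(0,\eta]$ and $\eps_0>0$, depending only on $d$ and $k$, such that the following holds for $\eps\le\eps_0$ and every $N$. The solution $U$ exists on $[0,1]$, satisfies \eqref{eq:H} there, and obeys
\begin{align}
\|\nabla U(\tau)\|_{L^\infty}&\le C/\tau,\label{eq:upper}\\
\partial_zU^z(\tau,0)&\ge1/\tau&&\text{if }\tau R_N\ge C_L,\label{eq:lower}\\
\|U(\tau)\|_{H^s}&\le C_{s,\eps}\,\tau^{-2}&&\text{if }s_c\le s<s_c+\beta.\label{eq:regular}
\end{align}
The constant $C_{s,\eps}$ is independent of $N$.
\end{proposition}

\begin{proof}
Assume \eqref{eq:H} on $[0,\tau_*]$, and take $\beta$ so small that \eqref{eq:increments} gives $e^{\ell_j-\ell_i}\le2^{(j-i)/2}$ for $i\le j$. Fix $j\le N$ and $x\in\supp q_j^0$. Along its trajectory,
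\[
\frac d{d\tau}\log X^r=\frac{U^r}r(X),\qquad \frac d{d\tau}\log|X^z|=\frac{U^z}z(X).
\]
By \eqref{eq:averages}, these two quantities are averages of components of $\nabla U$. The first is taken over the segment from $X$ to the axis, and the second over the segment from $X$ to the plane $\{z=0\}$. We estimate the contribution of each $U_i$.

\medskip
\textbf{(i) Outer shells, $i<j$.}
Every point $y$ of either segment has $|y|\le C\lambda_je^{\ell_j}$. By \eqref{eq:near} and \eqref{eq:decay},
\[
|\nabla U_i(y)-\nabla U_i(0)|\le C\Gamma_ie^{-3\eta\ell_i}\big(2^{i-j}e^{\ell_j-\ell_i}\big)^\eta\le C2^{-\eta(j-i)/2}E_i .
\]
By \eqref{eq:origin}, the constant matrices $\nabla U_i(0)$ with $i<j$ together contribute exactly $-\ell_j'/(d-1)$ to the first average and $\ell_j'$ to the second.

\medskip
\textbf{(ii) The shell itself and the inner shells, $i\ge j$.}
We have $X^r\ge c\lambda_je^{-\ell_j}$ and $\ell_j\le\ell_i$. The function $r^{-\eta}$ is constant on the second segment, and its average on the first is $(X^r)^{-\eta}/(1-\eta)$. By \eqref{eq:far} and \eqref{eq:decay}, the average of $|\nabla U_i|$ over either segment is at most
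\[
C\Gamma_ie^{-3\eta\ell_i}\Big(\frac{\lambda_i}{X^r}\Big)^\eta\le C\Gamma_ie^{-2\eta\ell_i}2^{-\eta(i-j)}\le C2^{-\eta(i-j)}E_i .
\]

\medskip
\textbf{(iii) Conclusion.}
Lemma \ref{lem:rem} gives $\|\nabla\tilde U\|_{L^\infty}\le C\eps^{1/2}$. We add the contributions, integrate in time, and use \eqref{eq:E}:
\[
\Big|\log\frac{X^r}{r}+\frac{\ell_j}{d-1}\Big|+\Big|\log\frac{X^z}{z}-\ell_j\Big|
\le C\sum_i2^{-\eta|i-j|/2}\int_0^1E_i\,d\tau+C\eps^{1/2}\le C(\beta+\eps^{1/2}).
\]
Also $\|\tilde q\|_{L^2}\le C\eps^{1/2}$. We fix $\beta$ and $\eps_0$ so small that the three quantities in \eqref{eq:H} are at most $1/2$, and that $\|\nabla\tilde U\|_{L^\infty}\le1$.

Those quantities vanish at $\tau=0$, and they are continuous in $\tau$, uniformly for $x$ in the finitely many compact sets $\supp q_j^0$. So \eqref{eq:H} persists for as long as $U$ exists in $[0,1]$. During that time,
\begin{equation}\label{eq:lip}
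\|\nabla U(\tau)\|_{L^\infty}\le1+C\sum_{j\le N}E_j(\tau).
\end{equation}
For fixed $N$ the right-hand side is bounded. By Lemma \ref{lem:smooth}, the solution exists on all of $[0,1]$.

Estimate \eqref{eq:upper} follows from \eqref{eq:lip} and \eqref{eq:E}. If $\tau R_N\ge C_L$, then Lemma \ref{lem:stretch} and $c_1L\ge2/\eta>8$ give
\[
\partial_zU^z(\tau,0)\ge\ell_N'(\tau)-1\ge\frac8\tau-1\ge\frac1\tau .
\]
Finally, for $s_c\le s<s_c+\beta$, \eqref{eq:Hsgain} and \eqref{eq:decay} give
\[
\|U_j(\tau)\|_{H^s}\le C\lambda_j^{s_c-s}E_j(\tau)\le C\eps^{s_c-s}\,\tau^{-2}\,2^{-(s_c+\beta-s)j}.
\]
This is summable in $j$. Since $s<3$, Lemma \ref{lem:rem} controls $\tilde U$, and \eqref{eq:regular} follows.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:1} and \ref{thm:2}]
Fix $\beta$ as in Proposition \ref{prop:main}. Take $\eps\le\eps_0$ so small that the bound $C\eps^{\kappa/2}$ in Lemma \ref{lem:rem} is at most $\delta$. Write $U^N$ for the solution with shells $0,\dots,N$, and put
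\[
u^N(t)=-U^N(1-t).
\]
These are smooth solutions of \eqref{eq:main} on $[0,1]$, with $\|u^N(t)\|_{H^k}\le\delta$.

By \eqref{eq:weak} and Lemma \ref{lem:weak}, the $u^N$ are uniformly Lipschitz in time with values in $H^{-n}$, for some $n$. By the Arzel\`a--Ascoli theorem in the weak topology, a subsequence satisfies $u^N(t)\rightharpoonup u(t)$ in $H^k$ for every $t\in[0,1]$. By \eqref{eq:regular}, for $t<1$ the convergence is also weak in $H^s$ for every $s<s_c+\beta$.

The limit is Lipschitz with values in $H^{-n}$, and it is locally bounded on $[0,1)$ in each of these spaces $H^s$. Interpolation shows that
\[
u\in C([0,1);H^s)\qquad\text{for every } s<s_c+\beta .
\]
Since $k<s_c$, Lemma \ref{lem:weak} and dominated convergence let us pass to the limit in the time-integrated form of \eqref{eq:weak}. So $u$ is a solution, and $\|u(0)\|_{H^k}\le\delta$.

For $s>s_c$, evaluation of the gradient at a point is a bounded linear functional on $H^s$. Hence \eqref{eq:upper} and \eqref{eq:lower} pass to the limit; for each $t<1$, the condition in \eqref{eq:lower} holds once $N$ is large. This proves \eqref{eq:rate}. When $k=1$, uniqueness is Lemma \ref{lem:unique}.
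\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The fields $u^N(0)=-U^N(1)$ are bounded in $H^s$ by \eqref{eq:regular}. On the other hand, \eqref{eq:aflat} at $\tau=0$ and \eqref{eq:sumGamma} give
\[
\|\nabla u^N(1)\|_{L^\infty}\ge\sum_{j\le N}a_j(0)\ge c\,(R_N-1)\longrightarrow\infty.\qedhere
\]
\end{proof}

\begin{remark}
The singular profile is explicit. As $t\to1$, $u(t)$ converges weakly in $H^k$ to $-\sum_{j\ge0}\mathcal U[q_j^0]$. By \eqref{eq:data}, the potential vorticity of this field equals
\[
-\beta\eps^\beta r^{-2k-\beta}g(z/r)\qquad\text{for }0<r\le\eps .
\]
\end{remark}

\section{The question of smoother data}\label{sec:smooth}

We end by indicating what prevents this construction from reaching smooth data. Let $k=1$ and $\nu=0$, so that $\kappa=d$. Lemma \ref{lem:kernel} gives
\[
|\partial_zu^z(t,0)|\le C\iint|q(t,r,z)|\,dr\,dz,
\]
and by \eqref{eq:pv} the right-hand side is conserved. A symmetric flow with finite total circulation therefore has bounded strain at the origin. Our solutions avoid this bound because $\sum_j\Gamma_j=\infty$, which is compatible with $u_0\in H^s$ only through the thinness of the initial shells.

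A singularity of the same type from smooth data would have to build up unbounded circulation around small loops by folding vortex lines. This cannot happen in the symmetry class used here. Within that class, it would be interesting to find the supremum of the exponents $s$ for which blow-up occurs. In the plane, Theorem \ref{thm:1} and the global theory place it in $(2,3]$.

\appendix

\section{Appendix}

\subsection{Smooth solutions}

The following is the classical energy method; compare \cite[Chapter 3]{MB}.

\begin{lemma}\label{lem:smooth}
Let $k>1/2$, and let $\nu$ be any real number if $k=1$, and zero otherwise. For divergence-free $u_0\in H^\infty$, the equation \eqref{eq:main} has a unique maximal solution $u\in C^1([0,T_*);H^\infty)$. It satisfies
\[
\frac d{dt}\|u\|_{H^k}^2=-2\nu\|\nabla u\|_{L^2}^2 .
\]
If $T_*<\infty$, then $\|\nabla u\|_{L^\infty}$ is unbounded on $[0,T_*)$.
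\end{lemma}

\begin{proof}
We have $\|\nabla u\|_{H^n}\le\|v\|_{H^n}$ for every integer $n\ge0$, and $\Delta u=u-v$ when $k=1$. The usual product and commutator inequalities therefore give
\[
\frac d{dt}\|v\|_{H^n}\le C_{n,\nu}\big(1+\|\nabla u\|_{L^\infty}+\|v\|_{L^\infty}\big)\|v\|_{H^n}.
\]
Existence follows by mollification, and uniqueness by an $L^2$ estimate for the difference of the fields $v$. The solution continues while $\nabla u$ and $v$ stay bounded. Pairing the equation with $u$ gives the energy identity.

Suppose $\nabla u$ is bounded on a finite time interval. The field $\curl v$ is transported and stretched by $u$, with source $\nu\big((1-\Delta)^{-1}-1\big)\curl v$. So it stays bounded in $L^2\cap L^4$. Then $\nabla v$ is bounded in $L^2\cap L^4$, and $\|v\|_{L^2}\le C(\|u\|_{L^2}+\|\nabla v\|_{L^2})$. By the Sobolev inequality, $v$ is bounded.
\end{proof}

\subsection{The weak formulation and uniqueness}

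Let $\phi$ be a smooth divergence-free field with all derivatives in $L^2$. The operator $\phi\cdot\nabla$ is skew-adjoint, so $\langle Au,\phi\cdot\nabla u\rangle=\frac12\langle[A,\phi\cdot\nabla]u,u\rangle$ for smooth $u$. Thus \eqref{eq:main} can be written as
\begin{equation}\label{eq:weak}
\begin{gathered}
\frac d{dt}\langle Au,\phi\rangle=\mathcal B(u,\phi)+\nu\langle u,\Delta\phi\rangle,\\
\mathcal B(u,\phi):=\langle Au,u\cdot\nabla\phi\rangle-\tfrac12\langle[A,\phi\cdot\nabla]u,u\rangle .
\end{gathered}
\end{equation}
A \emph{solution} is a divergence-free $u\in C_tH^k$ that satisfies \eqref{eq:weak} for all such $\phi$.

\begin{lemma}\label{lem:weak}
There is $m$ such that $|\mathcal B(u,\phi)|\le C\|u\|_{H^k}^2\|\phi\|_{H^m}$. If $s>k$ and $u^N\rightharpoonup u$ in $H^s$, then $\mathcal B(u^N,\phi)\to\mathcal B(u,\phi)$.
\end{lemma}

\begin{proof}
In Fourier variables, $\mathcal B(\cdot,\phi)$ is a quadratic form whose kernel is bounded by
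\[
C|\hat\phi(\xi-\zeta)|\Big(\langle\xi\rangle^{2k}|\xi-\zeta|+\big|\langle\xi\rangle^{2k}-\langle\zeta\rangle^{2k}\big|\,|\zeta|\Big)
\le C|\hat\phi(\xi-\zeta)|\,\langle\xi-\zeta\rangle^{m'}\langle\xi\rangle^k\langle\zeta\rangle^k
\]
for some $m'$, by the mean value theorem and Peetre's inequality. Young's inequality gives the first claim with $m=m'+2$.

The part of the form with $|\xi|,|\zeta|\le\Lambda$ has a Hilbert--Schmidt kernel, so it is weakly sequentially continuous. The remaining part is $O(\Lambda^{k-s})$, uniformly on bounded subsets of $H^s$. Letting $\Lambda\to\infty$ proves the second claim.
\end{proof}

\begin{lemma}\label{lem:unique}
Let $k=1$, $\nu\ge0$ and $s>s_c$. Two solutions in $C([0,T'];H^s)$ with the same initial value coincide.
\end{lemma}

\begin{proof}
Write $[u,\phi]=u\cdot\nabla\phi-\phi\cdot\nabla u$. For $u\in H^s$ we have $v\in L^2$, $u\in W^{1,\infty}$, and $\mathcal B(u,\phi)=\langle v,[u,\phi]\rangle$. Hence \eqref{eq:weak} extends to divergence-free $\phi\in H^1$, and $u\in C^1_tH^1$.

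Let $w=u_1-u_2$ be the difference of two solutions. We test with $w$. Since $[u_1,w]=[u_2,w]$,
\[
\frac12\frac d{dt}\|w\|_{H^1}^2+\nu\|\nabla w\|_{L^2}^2=\langle w-\Delta w,[u_2,w]\rangle .
\]
Here $w\in H^2$. After integrating by parts and using $\dv u_2=0$, the right-hand side is at most
\[
C\|\nabla u_2\|_{L^\infty}\|w\|_{H^1}^2+C\|\nabla w\|_{L^2}\big\||w|\,|\nabla^2u_2|\big\|_{L^2}.
\]
Because $s>s_c$, we have $\nabla^2u_2\in C_tL^p$ for some $p>d$. By the H\"older and Sobolev inequalities, the last term is at most $C\|\nabla^2u_2\|_{L^p}\|w\|_{H^1}^2$. Gr\"onwall's inequality gives $w=0$.
\end{proof}

\end{document}
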